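\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\F}{\mathbb{F}_2}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{A Five Percent Threshold for Quantum Fault-Tolerance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the threshold for universal quantum computation in Knill's
depolarizing noise model is at least $5\%$ per CNOT gate. The best previous
rigorous bound for depolarizing noise was $0.125\%$. The main step is a method
for preparing large CSS states whose errors are arbitrarily close to
independent, using only noisy operations.
\end{abstract}

\section{Noise and Thresholds}

A noisy quantum computer can run arbitrarily long computations if its error
rate is below a constant threshold. The values that have been proved for this
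constant lie far below the values suggested by simulation. Gottesman's 2005
survey~\cite{Gottesman} quotes $2\times10^{-5}$ for the former and up to $5\%$
for the latter. The larger figure is an extrapolation by Knill~\cite{Knill}.
We will prove that it can be achieved.

Our operations are the CNOT, waiting, measurement of $X$ or $Z$, and
preparation of $\ket0$, $\ket+$, $\ket{{+}i}\propto\ket0+i\ket1$ or
$\ket{\psi_{\pi/8}}\propto\ket0+e^{i\pi/4}\ket1$. Each takes one time step. As
in~\cite{Knill}, operations can run in parallel, any two qubits can interact,
and classical processing (including random bits) is free and reliable.

\begin{definition}
Pauli noise has {\em strength} $\gamma$ if faults at different locations are
independent, their distribution depends only on the type of operation, and:
\begin{enumerate}
\item each nontrivial Pauli error following a CNOT or a wait has probability
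at most $\gamma/15$;
\item a preparation gives the orthogonal state, and a measurement reports the
wrong outcome, each with probability at most $4\gamma/15$.
\end{enumerate}
\end{definition}

Knill's model is the case where waiting is noiseless and the other bounds are
equalities, so that a CNOT fails with probability $\gamma$.

\begin{theorem}\label{thm:main}
Under Pauli noise of strength $\gamma\le0.05$, any quantum circuit with $\ell$
locations can be simulated to accuracy $\epsilon$ with space and time overhead
${\rm poly}(\log(\ell/\epsilon))$. The protocol does not depend on the actual
fault probabilities.
\end{theorem}

To our knowledge, the best earlier rigorous bound for independent depolarizing
noise is $1.25\times10^{-3}$, due to Aliferis and Preskill~\cite{AP}.
Theorem~\ref{thm:main} improves it by a factor of $40$. Analyses of
postselection by Aliferis, Gottesman and Preskill~\cite{AGP2} and by
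Reichardt~\cite{Reichardt} also give values near $10^{-3}$.

We follow Knill's plan of teleporting gates through postselected ancillas in a
large code. Eastin~\cite{Eastin} and Fern~\cite{Fern} calculated thresholds for
this plan {\em assuming} independent errors on the qubits of each ancilla, and
Fern obtained about $6.9\%$. The difficulty is to produce such ancillas, since
an encoding circuit creates strong correlations. Our contribution is to produce
them, by growing each ancilla one gate at a time and proving that purification
keeps the correlations under control.

From now on $\gamma/15=1/300$. All numerical bounds come from substituting into
the formulas given and rounding in the safe direction.

\section{CSS States}

A CSS state on $n$ qubits is $\Psi\propto\sum_{c\in C_X}\ket c$, where
$C_X\subseteq\F^n$ is a linear code. Put $C_Z=C_X^\perp$. The effect of a Pauli
error on $\Psi$ depends only on its class
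\[
(s,t)\in\Gamma=(\F^n/C_X)\times(\F^n/C_Z).
\]
We call $s$ the $X$-class and $t$ the $Z$-class. Write $|e|$ for Hamming
weight, fix $\rho=0.115$, and set
\[
W(s)=\sum_{e\in s}\rho^{|e|},\qquad
\Phi_X=W(C_X)-1,\qquad \Phi_Z=W(C_Z)-1 .
\]
The quantity $\Phi=\max(\Phi_X,\Phi_Z)$ is small when the state has few
stabilizers of low weight.

\begin{definition}
A CSS state is {\em admissible} if $\Phi\le0.0058$ and both $C_X$ and $C_Z$
have distance at least $4$. A nonnegative function $\mu$ on $\{I,X,Y,Z\}$ is
{\em $X$-tame} if $\mu(I)=1$ and
\[
\mu(X)\le x=0.026,\qquad \mu(Y)\le y=0.0084,\qquad \mu(Z)\le z=0.009 .
\]
It is {\em $Z$-tame} if this holds with $X$ and $Z$ exchanged.
\end{definition}

A tame function gives the relative probabilities, or odds, of the errors on one
qubit. The next two sections prove the following.

\begin{theorem}\label{thm:prep}
Let $\Psi$ be a CSS state with $\Phi(\Psi)\le10^{-5}$. There is a postselected
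circuit which, under any Pauli noise of strength $0.05$, outputs $\Psi$ with a
Pauli error, and which accepts whenever it has no faults. Conditioned on
acceptance, the error class is within total variation distance $5\Phi(\Psi)$ of
the class of independent single-qubit errors with $X$-tame odds. The same holds
with $Z$-tame in place of $X$-tame.
\end{theorem}

We will need two inequalities for cosets. The first is standard.

\begin{lemma}\label{lem:coset}
For any coset $s$ of a linear code $C$,
\[
W(s)\le W(C),\qquad
\sum_{e,e'\in s,\ e\ne e'}\rho^{|e|+|e'|}\le W(C)^2-1 .
\]
\end{lemma}

\begin{proof}
For $r_i\in[0,1]$, the function $e\mapsto\prod_i r_i^{e_i}$ has nonnegative
Fourier coefficients $\prod_i(1\pm r_i)$. By Poisson summation, its sum over
$s$ is at most its sum over $C$. This gives the first inequality. The second
sum equals
\[
\sum_{c\in C\setminus0}\rho^{|c|}\sum_{e\in s}\rho^{2|e\setminus c|},
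\]
where words are identified with their supports. Each inner sum is largest for
$s=C$, by the same argument. For $s=C$, the whole expression is at most
$W(C)^2-1$.
\end{proof}

\section{Purification}

We use the recurrence protocol of D\"ur, Aschauer and Briegel~\cite{ADB,DAB}.
An {\em $X$ round} takes two independent copies of $\Psi$, made by the same
circuit, and applies a transversal CNOT from the first to the second. It
measures the second in the $Z$ basis, and keeps the first if the outcome lies
in $C_X$. A {\em $Z$ round} exchanges $X$ and $Z$ and reverses the CNOT. The
transversal CNOT fixes $\Psi\otimes\Psi$, so the first copy remains $\Psi$ up
to a Pauli error.

Rounds always alternate. Our noise bounds are symmetric between $X$ and $Z$, so
we state everything for the case where an $X$ round comes next. After that
round, the roles of $X$ and $Z$ in the definitions are exchanged.

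First consider a single position, at which each copy has an independent error
with $X$-tame odds $\mu$. Let $\nu_f(E)$ be the weight of the event that the
kept qubit has error $E$ and the measured bit is flipped by $f\in\F$. Include
the faults in the round, and normalize so that $\nu_0(I)=1$. The map
$\mu\mapsto\nu_0$ is the one iterated in~\cite{Fern}. We must also control
$\nu_1$. Let $*$ denote convolution and $\delta$ its identity element.

\begin{lemma}\label{lem:site}
The function $\nu_0$ is $Z$-tame, and $\nu_1=\beta*\nu_0$ for a real function
$\beta$ satisfying, in the order $I,X,Y,Z$,
\begin{equation}\label{eq:beta}
|\beta|\le(0.0475,\ 0.034,\ 0.0165,\ 0.017).
\end{equation}
Put $u=0.0071$. If $\mu=\delta$, then $\nu_0(E)\le u$ for $E\ne I$. If
$\mu(E)\le u$ for $E\ne I$, then
\begin{equation}\label{eq:beta2}
|\beta|\le(0.0282,\ 0.0147,\ 0.0147,\ 0.0149).
\end{equation}
\end{lemma}

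\begin{proof}
Without new faults, the unnormalized weight of $(E,f)$ is at most $a(E,f)$:
\[
\begin{array}{c|cccc}
 & I & X & Y & Z\\ \hline
f=0 & 1+z^2 & x^2+y^2 & 2xy & 2z\\
f=1 & x+yz & x+yz & y+xz & y+xz
\end{array}
\]
The faults in the CNOT and the measurement add a random pair to $(E,f)$. This
pair is $(I,0)$ with probability at least $(286/300)(296/300)$. Each pair with
$E\ne I$ has probability at most $2/300$, and hence odds at most $u$. The odds
of $(I,1)$ are at most $2/286+4/296\le u+0.0135$. The normalizing factor is at
least $1$, so
\[
\nu_f(E)\le a(E,f)+0.0135\,a(E,1-f)+u(1+x+y+z)^2 .
\]
This gives
\[
\nu_0\le(1,\ 0.0089,\ 0.0083,\ 0.0259),\qquad
\nu_1\le(0.0474,\ 0.0339,\ 0.0164,\ 0.0167).
\]
With $x,y,z$ all replaced by $u$, it gives
$\nu_1\le(0.0281,0.0146,0.0146,0.0148)$. The claim for $\mu=\delta$ is just the
bound on the odds of a fault.

Write $\nu_0=\delta+\xi$. Since $\|\xi\|_1\le0.0434$, the function $\nu_0$ is
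invertible under convolution, and
$\|\beta\|_\infty\le0.0474/(1-0.0434)<0.05$. Now
\[
\beta=\nu_1-\nu_1*\xi+\beta*\xi*\xi .
\]
We have $0\le\nu_1*\xi\le0.0021$, so $|\nu_1-\nu_1*\xi|$ obeys the bounds found
for $\nu_1$. The last term is at most $10^{-4}$ in absolute value.
\end{proof}

To describe correlated errors, we write the error distribution on $\Gamma$, up
to normalization, as
\begin{equation}\label{eq:form}
\alpha*\mu_1*\cdots*\mu_n,\qquad \alpha(0,0)=1 .
\end{equation}
Here $\mu_i$ is $X$-tame and acts on qubit $i$. The {\em defect} $\alpha$ is a
real function on $\Gamma$, which may take negative values. (Reichardt
\cite{Reichardt} also compares with product distributions, using convex
mixtures of them.) By {\em mass} we mean a sum of absolute values. Define
\[
A_s=\sum_t|\alpha(s,t)|,\qquad A=\sum_{s\ne0}A_s,\qquad
B=\sum_{t\ne0}|\alpha(0,t)| .
\]
Thus $A$ is the mass that the next round can detect, and $B$ is the mass that
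it cannot.

Let $\bar\beta$ be the vector in (\ref{eq:beta}) or (\ref{eq:beta2}). Let $r$
be the sum of its entries, $r_0=\bar\beta(I)+\bar\beta(X)$, and $q=r_0/r$. In
both cases $q\ge1/2$ and $q^3\le0.356$. For a coset $s\ne0$ of $C_X$, let $n_s$
be the number of weight-one words in $s$, and put
\[
\sigma_s=\sum_{e\in s,\ |e|\ge2}q^{\min(|e|,3)}\,r^{|e|}.
\]
Choose constants $\varphi,\theta,\omega,\zeta$ with
$\varphi\le\min(\theta,\omega)$ such that, for all $s\ne0$,
\begin{equation}\label{eq:const}
\varphi\ge\sum_{e\in C_X\setminus0}r^{|e|},\quad
\theta\ge\sum_{e\in s}r^{|e|},\quad
\omega\ge n_sr_0+\sigma_s,\quad
\zeta\ge n_sr_0+2\sigma_s .
\end{equation}

\begin{lemma}\label{lem:round}
Suppose both codes have distance at least $4$, $|\beta|\le\bar\beta$ at every
position, and $\sum_{s\ne0}A_s^2\le cA^2$. Define
\begin{align*}
K(A,B)&=0.36\,\varphi(1+B)^2+\zeta A(1+B)+\omega A^2,\\
\hat B(A,B)&=(cA^2+K)/(1-K),\\
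\hat D(A,B)&=2B+B^2+cA^2+\varphi(1+B)^2+2\theta A(1+B)+\theta A^2 .
\end{align*}
If $K<1$ and $\hat D\le1$, the accepted output has the form (\ref{eq:form}),
with $X$ and $Z$ exchanged, and its defect satisfies $B'\le\hat B$ and
$A'+B'\le\hat D$.
\end{lemma}

The number of qubits does not appear in these bounds. We may always take $c=1$.

\begin{proof}
Before normalization, the round is bilinear in the two input distributions.
Suppose the defects of the first and second copies take the values $(s,t)$ and
$(s',t')$. They contribute $(s,t+t')$ to the output error. The round accepts
exactly when the remaining flips form a word $e\in s+s'$. By
Lemma~\ref{lem:site}, the output is proportional to $\tilde\alpha$ convolved
with the functions $\nu_0$ of all the positions, where
\[
\tilde\alpha=\sum_{s,t,s',t'}\alpha(s,t)\,\alpha(s',t')
\sum_{e\in s+s'}\delta_{(s,t+t')}*\beta^e,
\qquad \beta^e=\bigotimes_{i\in e}\beta_i .
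\]
The classes counted by $B'$ are $\mathcal B=\{(s,0):s\ne0\}$.

Consider first the terms with $e=0$, so that $s=s'$. Those with $s=0$
contribute $\sum_t\alpha(0,t)^2\ge1$ at the origin, nothing on $\mathcal B$,
and mass at most $2B+B^2$ elsewhere. Those with $s\ne0$ have mass at most
$cA^2$, none of it at the origin.

Since $\beta^e$ has mass at most $r^{|e|}$, the terms with $e\ne0$ have total
mass at most $\varphi(1+B)^2+2\theta A(1+B)+\theta A^2$. We claim that they put
mass at most $K$ on $\mathcal B$, and at most $K$ at the origin.

Landing in either place requires the error from $\beta^e$ to have one
particular $Z$-class. Fix its $Z$-part on all but $\min(|e|,3)$ positions of
$e$. Since $C_Z$ has distance at least $4$, at most one completion has the
required class. The relevant mass is therefore at most
$q^{\min(|e|,3)}r^{|e|}$. Terms with $s=s'=0$ thus contribute at most
$0.36\,\varphi(1+B)^2$, and terms with $s,s'\ne0$ at most $\omega A^2$. Terms
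with exactly one of $s,s'$ nonzero and $|e|\ge2$ contribute at most
$\sum_{s\ne0}2\sigma_sA_s(1+B)$.

It remains to treat $|e|=1$ with exactly one of $s,s'$ nonzero. If $s\ne0$, the
output has nonzero $X$-class when $\beta^e$ supplies $I$ or $Z$, and zero
$X$-class when it supplies $X$ or $Y$. Only one member of each pair can give
the required $Z$-class. This puts mass at most $\bar\beta(I)$ on $\mathcal B$
and at most $\bar\beta(X)$ at the origin. If instead $s'\ne0$, these two bounds
are exchanged. Together the two cases contribute at most
$\sum_{s\ne0}n_sr_0A_s(1+B)$ to each place, which proves the claim.

Let $h\le K$ be the mass that the terms with $e\ne0$ put at the origin. Then
$\tilde\alpha(0,0)\ge1-h$. Dividing by it gives $B'\le\hat B$ and
$A'+B'\le(\hat D-h)/(1-h)\le\hat D$.
\end{proof}

We use two sets of constants. The {\em general} set applies to any admissible
state, with (\ref{eq:beta}). The {\em initial} set applies when $C_X=C_Z$ is
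the $[8,4,4]$ extended Hamming code and (\ref{eq:beta2}) holds.
\[
\begin{array}{l|cc|cccc}
 & r_0 & r & \varphi & \theta & \omega & \zeta\\ \hline
\text{general} & 0.0815 & 0.115 & 0.0058 & 0.158 & 0.097 & 0.116\\
\text{initial} & 0.0429 & 0.0725 & 0.0004 & 0.076 & 0.044 & 0.045
\end{array}
\]
To verify the first row, let $\tau$ be the part of $W(s)$ from words of weight
at least $2$, and note that $1.0058^2-1<0.01164$. If $n_s=1$, those words have
weight at least $3$. Lemma~\ref{lem:coset} then gives
$2\rho\tau+\tau^2-\rho^3\tau<0.01164$, so $\tau<0.043$ and
$\sigma_s<0.0154$. If $n_s=0$, it gives $\tau^2-\rho^2\tau<0.01164$, so
$\tau<0.115$ and $\sigma_s\le q^2\tau<0.058$. These imply (\ref{eq:const}). The
second row follows from the weight enumerator $1+14r^4+r^8$ of the code and
those of its other cosets, $r+7r^3+7r^5+r^7$ and $4r^2+8r^4+4r^6$.

Say that a defect is {\em bounded by} $(b,d)$ if $B\le b$ and $A+B\le d$. Both
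$\hat B$ and $\hat D$ increase with $A$ and with $B$. Furthermore,
\begin{align*}
(\partial_A-\partial_B)K&=(\zeta-0.72\varphi)(1+B)+(2\omega-\zeta)A,\\
(\partial_B-\partial_A)\hat D&=2(1+B)(1+\varphi-\theta)-2cA .
\end{align*}
Both are nonnegative when $cA\le0.8$, as will always be the case. A round
therefore takes the bound $(b,d)$ to
\[
F(b,d)=\bigl(\hat B(d,0),\ \hat D(d-b,b)\bigr).
\]
We need four values of this map:
\begin{equation}\label{eq:table}
\begin{array}{lc|l|c|l}
\text{constants} & c & (b,d) & K(d,0)\le & F(b,d)\le\\ \hline
\text{general} & 1 & v_0=(0.0056,\,0.024) & 0.00493 & (0.00554,\,0.02334)\\
\text{general} & 1 & v_1=(0.048,\,0.155) & 0.02240 & (0.0475,\,0.1534)\\
\text{general} & 1/7 & v_2=(0.17,\,0.585) & 0.10315 & (0.1696,\,0.5821)\\
\text{initial} & 1/7 & (0.164,\,0.804) & 0.06477 & (0.168,\,0.559)
\end{array}
\end{equation}
Call a noisy copy of a state {\em clean} if its errors have the form
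(\ref{eq:form}) with defect bounded by $v_0$.

\begin{lemma}\label{lem:converge}
For an admissible state, a fixed number of rounds makes a defect bounded by
$v_1$ clean. The same holds for $v_2$ if $c=1/7$ is valid in every round. A
clean state stays clean under further rounds, and eventually satisfies
$A+B\le4.2\,\Phi$.
\end{lemma}

\begin{proof}
Along the segment from $v_0$ to $v_j$, both $b$ and $d-b$ increase linearly.
Each component of $F$ is thus a power series with nonnegative coefficients in
the parameter of the segment, and is convex. By (\ref{eq:table}), both
components of $v-F(v)$ are at least $6\times10^{-5}$ at the endpoints, and hence
on the whole segment. Each round therefore moves the bound a fixed distance
along the segment, until it reaches $v_0$.

If $\Phi/0.0058\le t\le1$, we may replace $\varphi$ by $t\varphi$ and keep the
other constants. The bound $tv_0$ is then mapped to at most
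$tF(v_0)\le0.99\,tv_0$. Iterating gives $A+B\le0.024\,\Phi/0.0058$.
\end{proof}

\section{Growing an Ancilla State}

Call an admissible state {\em reachable} if some postselected circuit outputs a
clean copy of it, with all qubits finishing at the same time. All tests in the
circuit are evaluated at the end. This gives the same conditional distribution
as testing after each round, and no qubit has to wait for an intermediate
result. By adding a round, we can choose which type of round comes next.

\begin{lemma}\label{lem:moves}
An admissible state is reachable if it is (a) a tensor product of two reachable
states, (b) a tensor factor of a reachable state, or (c) the result of one CNOT
on a reachable state.
\end{lemma}

\begin{proof}
For (a), start the two circuits so that they finish together. The product of
the defects is bounded by $(0.012,0.049)$. For (b), discard the other factor
and sum $\alpha$ over its classes. If this moves mass $h$ to the origin, the
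new $A+B$ is at most $(0.024-h)/(1-h)\le0.024$. Both bounds are below $v_1$, so
Lemma~\ref{lem:converge} applies.

For (c), let the gate act on qubits $i$ and $j$. Conjugating $\alpha$ by it
preserves $A$ and $B$. Let $\kappa$ be the conjugate of $\mu_i*\mu_j$,
convolved with the odds of the gate's faults, each at most $1/285$. We absorb
$\kappa$ into the defect and reset $\mu_i=\mu_j=\delta$.

The total weight of $\kappa$ is at most $1.0434^2(300/285)<1.146$. The terms in
which no factor has an $X$-part have weight at most $1.009^2(288/285)<1.029$.
The other terms have weight at most $0.118$, since their sum is largest when
all odds take their maximum values. Among these, the ones whose $X$-parts
cancel have weight at most $(1.0434^2-1.009^2)(4/285)<0.001$. After
normalization, $\kappa$ therefore has $A\le0.118$, $B\le0.03$ and
$A+B\le0.146$.

Its convolution with the clean defect is at least $1-0.024(0.146)>0.9964$ at
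the origin. Normalizing as before, the new defect satisfies
\begin{align*}
A+B&\le1.024(1.146)-1<0.174,\\
A&\le[\,0.024(1.146)+1.0056(0.118)\,]/0.9964<0.147,\\
B&\le[\,1.0056(1.03)-1+0.024(0.118)\,]/0.9964<0.039 .
\end{align*}
One round gives $B'\le\hat B(0.147,0.039)<0.045$ and
$A'+B'\le\hat D(0.135,0.039)<0.152$. This is below $v_1$, so further rounds make
the state clean.

Qubits $i$ and $j$ now finish one step later than the rest. This does not
obstruct the rounds, which only couple corresponding qubits of identically
scheduled copies. To restore the timing, insert one wait on each of the other
qubits, one qubit at a time, purifying after each insertion. The estimates
above hold with a wait in place of the CNOT.
\end{proof}

We can describe a CSS state by a bipartite graph with {\em inputs} prepared in
$\ket+$, {\em outputs} prepared in $\ket0$, and a CNOT from input to output
along each edge. If $M$ is the adjacency matrix, then
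\[
C_X=\{(v,Mv)\},\qquad C_Z=\{(M^Tw,w)\}.
\]
Every CSS state has this form, by row reduction. Adding or removing an edge
takes one CNOT. Our starting point is the cube $G_0$, whose matrix is the
$4\times4$ all-ones matrix minus the identity. Both of its codes are the
$[8,4,4]$ code, and $\Phi(G_0)=14\rho^4+\rho^8<0.002449$.

\begin{lemma}\label{lem:seed}
The cube is reachable.
\end{lemma}

\begin{proof}
Prepare it directly with three layers of four CNOTs, and put all errors into
the defect, so that $\mu_i=\delta$. Each preparation fault has odds at most
$1/74$. The first layer makes Bell pairs, so its faults reduce to errors on the
outputs, with odds at most $1/72$ for each of $X,Y,Z$. Faults in the other
eight gates have odds at most $1/285$ each. The total weight of all fault
patterns, and the weight of those with no $X$-part, are thus at most
\[
\left(\tfrac{75}{74}\right)^8\left(\tfrac{75}{72}\right)^4
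\left(\tfrac{300}{285}\right)^8<1.976,\qquad
\left(\tfrac{75}{74}\right)^4\left(\tfrac{73}{72}\right)^4
\left(\tfrac{288}{285}\right)^8<1.2125 .
\]
The remaining patterns have weight at most the difference of these two
products. Hence $A+B\le0.976$ and $A\le0.764$.

To bound $B$ we must include $X$-parts which cancel. Group the faults that have
an $X$-part into $36$ events, each with odds at most $w=4/285$: one for each
$\ket0$ preparation, two ($X$ and $Y$) for each gate in the first layer, and
three (one per nonzero $X$-part) for each later gate. An $X$ on an input is
equivalent to $X$ on all the outputs joined to it so far. Each event thus gives
a nonzero pattern on the outputs, which determines its $X$-class.

A pattern of weight one comes from six events: one preparation, and two, two
and one from the three layers. A pattern of weight two comes from at most four
events, since two outputs have two common neighbors. A pattern of weight three
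comes from one. So at most $6\cdot36^{k-1}/k!$ sets of $k\ge2$ events cancel,
and
\[
1+B\le1.2125\left[1+\tfrac16\left(e^{36w}-1-36w\right)\right]<1.244 .
\]

Before each round, relabel each copy by an independent random automorphism of
the code. The $\mu_i$ are all equal, so this just averages $\alpha$, and does
not increase $A$ or $B$. The automorphism group is the affine group of $\F^3$.
Its orbits on the nonzero cosets have sizes $8$ and $7$. Thus $A_s\le A/7$, and
we may take $c=1/7$.

By Lemma~\ref{lem:site}, the initial constants apply in the first two rounds.
The first gives $B'\le\hat B(0.764,0.244)<0.164$ and
$A'+B'\le\hat D(0.732,0.244)<0.804$. By (\ref{eq:table}), the second gives a
bound below $v_2$. Now apply Lemma~\ref{lem:converge}.
\end{proof}

What remains is to find a path of admissible states from the cube to $\Psi$.
Write $G\to G'$ for a graph obtained from the disjoint union of $G$ and $G'$ by
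adding edges from inputs of $G$ to outputs of $G'$.

\begin{lemma}\label{lem:oneway}
For any choice of the added edges,
\[
1+\Phi_X(G\to G')\le(1+\Phi_X(G))(1+\Phi_X(G')),
\]
and the distance of $C_X$ is at least the smaller of its distances for $G$ and
$G'$. The same statements hold for $Z$.
\end{lemma}

\begin{proof}
A word of $C_X$ consists of a codeword for $G$, together with a word in a coset
of the code for $G'$. The coset is determined by the first part, and is the code
itself when the first part is zero. This gives the distance, and
Lemma~\ref{lem:coset} gives the inequality. For $C_Z$, exchange $G$ and $G'$.
\end{proof}

\begin{lemma}\label{lem:double}
For each $j$ there is a reachable graph $G_j$ with $2^{j+2}$ inputs, $2^{j+2}$
outputs, and $\Phi(G_j)\le g=0.00288$.
\end{lemma}

\begin{proof}
If $G_j$ has matrix $M$, give $G_{j+1}$ the matrix
$\left(\begin{smallmatrix}M&0\\N&M^T\end{smallmatrix}\right)$ with $N$
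symmetric. Like the matrix of $G_0$, this equals its transpose up to
relabeling. Hence $\Phi_X=\Phi_Z$ at each level, and $G_{j+1}$ has the form
$G_j\to G_j$.

The average of $W$ over the cosets of either code of $G_j$ is $\lambda^{2^j}$,
where $\lambda=(1+\rho)^8/16<0.1494$. For a uniformly random symmetric $N$ and
$v\ne0$, the vector $Nv$ is uniform. So some $N$ gives
$\Phi(G_{j+1})\le(1+\lambda^{2^j})\Phi(G_j)$. Multiplying these inequalities
gives $\Phi(G_j)\le\Phi(G_0)/(1-\lambda)<g$.

Starting from two copies of $G_j$, add the edges of $N$ one at a time. Every
intermediate graph is admissible by Lemma~\ref{lem:oneway}, since
$(1+g)^2<1.0058$. Reachability follows by induction from
Lemmas~\ref{lem:moves} and~\ref{lem:seed}.
\end{proof}

These graphs serve as scaffolding. Between two very large ones, a smaller graph
can be rewired freely.

\begin{proof}[Proof of Theorem~\ref{thm:prep}]
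The state $\Psi$ is admissible, since $\Phi(\Psi)<\rho^3$. Put
$\varepsilon=10^{-6}$. Let $S=G_j$, where $j$ is large enough that $S$ has at
least as many inputs and outputs as $\Psi$ and
$\lambda^{2^j}\le\varepsilon/3$. Let $L$ and $R$ be copies of $G_k$, where
$2^{|S|}\lambda^{2^k}\le\varepsilon/3$.

Choose the edges of $S\to R$ uniformly at random. Each nonzero vector $v$ on the
inputs of $S$ then determines a uniform coset $s_v$ of the code $C_X$ of $R$.
The nonnegative quantities
\[
\sum_{v\ne0}W(s_v)\qquad\text{and}\qquad\Phi_Z(S\to R)-\Phi_Z(S)
\]
have expectations at most $2^{|S|}\lambda^{2^k}$ and $g\lambda^{2^j}$. By
Markov's inequality, we can fix the edges so that both are at most
$\varepsilon$. The first quantity does not involve the edges inside $S$. Choose
the edges of $L\to S$ in the same way, with $X$ and $Z$ exchanged. Then for
{\em any} graph $U$ on any subset of the vertices of $S$, with the chosen edges
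to $L$ and $R$,
\begin{equation}\label{eq:scaffold}
\Phi_X(U\to R)\le g+\varepsilon,\qquad \Phi_Z(L\to U)\le g+\varepsilon .
\end{equation}
The corresponding codes have distance at least $4$, because the words not
already present in $R$ or $L$ contribute at most $\varepsilon<\rho^3$.

Now make the following changes, one edge at a time.
\begin{enumerate}
\item Join $S$ to $R$. The result has $\Phi\le g+\varepsilon$. Then join $L$ to
it.
\item Change the edges inside $S$ until it consists of the graph of $\Psi$ and
a set $U$ of isolated vertices. To bound $\Phi_X$, view the whole graph as
$L\to(S\to R)$. To bound $\Phi_Z$, view it as $(L\to S)\to R$.
\item Remove the edges joining $\Psi$ to $L$ and $R$. To bound $\Phi_X$, view
the graph as $L\to(\Psi\to(U\to R))$. To bound $\Phi_Z$, view it as
$((L\to U)\to\Psi)\to R$.
\end{enumerate}
By Lemma~\ref{lem:oneway} and (\ref{eq:scaffold}), every graph on this path has
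both distances at least $4$, and
\[
1+\Phi\le(1+g+\varepsilon)^2(1+10^{-5})<1.0058 .
\]
At the end $\Psi$ is a tensor factor, so it is reachable by
Lemma~\ref{lem:moves}.

Purify until $D=A+B\le4.2\,\Phi(\Psi)$, ending with either type of round. The
defect, divided by its sum, is within $2D/(1-D)$ of $\delta$ in $\ell^1$ norm.
Convolution with a probability distribution cannot increase this distance. The
total variation distance is thus at most $D/(1-D)\le5\Phi(\Psi)$.
\end{proof}

\section{Fault-Tolerant Gates}

We next choose a code. Let $n=2k+1$, and take a uniformly random pair of
subspaces $C_2^\perp\subset C_1\subset\F^n$ of dimensions $k$ and $k+1$. They
define an $[[n,1]]$ CSS code. A given nonzero word lies in $C_i$ with
probability at most $2^{-k}$. The expectation of $W(C_i)-1$ is therefore at
most $2^{-k}(1+\rho)^n$, which tends to zero since $1+\rho<\sqrt2$.

Say that {\em decoding fails} on an error $e$ if $e$ is not the unique lightest
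word in its coset of $C_i$. For independent bit flips with probability $0.103$,
the average probability of failure is at most
\[
\Pr\bigl(|e|>0.105\,n\bigr)+2^{nh_2(0.105)-k}.
\]
This also tends to zero, since the binary entropy $h_2(0.105)$ is below
$0.485$. Fix a sequence of codes for which $W(C_i)-1$ and the failure
probability tend to zero for both $i$. Decoding fails exactly when $e$ covers
at least half of a nonzero codeword. This event is monotone in $e$, so the
bound also holds for unequal flip probabilities that are at most $0.103$.

We perform encoded gates by teleportation~\cite{GC,Knill}. An encoded wait uses
an encoded Bell pair. An encoded CNOT uses the four-block state obtained by
applying a CNOT to halves of two encoded Bell pairs. In each case we make
transversal Bell measurements between the data blocks and the input blocks of
the ancilla, and decode the outcomes. Encoded preparation of $\ket0$ or $\ket+$
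uses a one-block ancilla, and encoded measurement is transversal. Pauli
corrections are tracked classically.

Each ancilla is a CSS state on $m\le4$ blocks with $C_X\subseteq C_1^m$ and
$C_Z\subseteq C_2^m$. Its $\Phi$ tends to zero, so Theorem~\ref{thm:prep}
applies for large $n$. We run enough attempts in parallel that one is accepted
with probability $1-o(1)$. If none is, we use an arbitrary attempt. By coupling,
we can represent the error on each ancilla by a Pauli operator which, except
with probability $o(1)$, equals a product of independent tame errors. As
in~\cite{Fern}, we arrange for opposite types to meet: ancillas are $X$-tame at
even time steps and $Z$-tame at odd ones.

An ancilla for step $t$ has its last CNOTs at step $t-2$. It waits during step
$t-1$, while the last test is measured. At step $t$ its input blocks interact
with the data and its output blocks wait. The output blocks are the data for
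step $t+1$. A bit in a Bell measurement can therefore be flipped by two tame
errors of opposite types, one CNOT, one measurement, and three waits. With
independent tame errors, the flips at different positions are independent, and
each flip probability $p$ satisfies
\begin{align*}
1-2p&\ge(1-2x-2y)(1-2y-2z)\left(1-\tfrac{16}{300}\right)
\left(1-\tfrac{8}{300}\right)\left(1-\tfrac{4}{300}\right)^3\\
&>0.795 .
\end{align*}
Thus $p<0.103$. An encoded measurement has fewer sources of error. All of these
encoded operations therefore fail with probability tending to zero as $n$
grows, and a failure causes only an encoded Pauli error or a wrong outcome.

For universality, we teleport physical copies of $\ket{{+}i}$ and
$\ket{\psi_{\pi/8}}$ into the code. The ancilla is a Bell pair between one bare
qubit and one block. It has $\Phi\le\max_iW(C_i)-1$, so
Theorem~\ref{thm:prep} again applies. The encoded state is correct unless there
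is an error on the bare qubit, in its wait, in the CNOT, in the physical
preparation, or in one of the two measurements. The probability of avoiding all
of these is at least
\[
\frac{(0.99)(0.95)}{1.0434}\left(\frac{74}{75}\right)^3>0.865 .
\]
Up to $o(1)$, we obtain independent encoded copies with error probability below
$0.135$.

Write $P={\rm diag}(1,i)$. A copy of $\ket{{+}i}$ implements $P$ with a CNOT, a
measurement and a Pauli correction, and a wrong copy causes a $Z$ error. We
distill these states with the $7$-qubit code, as in~\cite{RHG}. Encode half of
a Bell pair in that code, apply $P$ to its seven qubits, measure them in the $X$
basis, and accept if the outcome is a Hamming codeword. The other half is then
a known eigenstate of $Y$, unless the errors formed a codeword of odd weight.
The odds of error change from $o$ to $(7o^3+o^7)/(1+7o^4)$, which is at most
$o/5$ for $o\le0.16$. Since $0.135/0.865<0.16$, iteration gives arbitrarily
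accurate $P$ gates. The same gate circuit with $X$ and $Z$ exchanged gives
$HPH$, where $H$ is the Hadamard gate. We thus have the whole Clifford group.

Finally, Bravyi and Kitaev~\cite{BK} showed that ideal Clifford operations
distill independent copies of $\ket{\psi_{\pi/8}}$ to arbitrary accuracy when
their error probability is below $0.141$. Our copies meet this condition, and
the distilled states implement the $\pi/8$ rotation.

\section{The Threshold}

To finish, we use the standard threshold theorem for local stochastic
noise~\cite{AB,AGP1}. It provides a constant $p_0>0$ with the following
property. Suppose that any $m$ specified locations are all faulty with
probability at most $p_0^m$, with arbitrary behavior at the faulty locations.
Then a circuit with $\ell$ locations can be simulated to accuracy $\epsilon$
with space and time overhead ${\rm poly}(\log(\ell/\epsilon))$, using Clifford
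operations and the $\pi/8$ rotation.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace each location in that simulation by a gadget built from the encoded
operations above, including any distillation it needs. Pad the gadgets with
encoded waits to a common even duration, so that each output block comes from
a final wait which does not depend on any measurement outcome. Sample in advance
the physical faults for each of the finitely many branches of each gadget.

Call a gadget {\em bad} if decoding fails in any branch, or if a distillation
fails to deliver the correct state. This event does not depend on the encoded
data. A gadget which is not bad performs its ideal operation on the encoded
qubits, and a bad one acts only on its own encoded qubits. Choose first the
size of the distillation circuits, then $n$, and then the number of attempts
per ancilla, so that each gadget is bad with probability at most $p_0^7$. These
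choices depend only on our bounds for the noise.

Whether a gadget is bad depends only on its own random variables and those of
its immediate predecessors, which determine the physical errors on its input
blocks. Each gadget thus shares variables with at most six others: two
predecessors, two successors, and two other successors of its predecessors.
Among any $m$ gadgets we can find at least $m/7$ that share none. All $m$ are
therefore bad with probability at most $p_0^m$, and the standard theorem
applies. The gadgets have constant size, so they change the overhead only by a
constant factor.
\end{proof}

The theorem also covers other common conventions. Suppose every location,
including each wait, preparation and measurement, fails with the same
probability $p$, with depolarizing faults after gates and waits. Then any
$p\le1\%$ is tolerated. If the Pauli faults have an arbitrary bias, any
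$p\le1/300$ is tolerated.

The constant in the overhead is enormous, since each round doubles the number
of copies and almost every attempt is rejected. The protocol is not a practical
one. The proof also relies on long-range gates and on independent Pauli faults.
It does not improve the bound $1.04\times10^{-3}$ for independent faults of
arbitrary type~\cite{AGP2}, or $0.67\times10^{-3}$ for adversarial local
stochastic noise~\cite{AP}. Finally, our tightest estimates occur while the
ancilla is being grown, and not in the final teleportation. Whether a better
analysis of the growth can reach Fern's conditional value of $6.9\%$ remains
open.

\end{document}
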